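\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\X}{\mathcal{X}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\ee}{\underline{e}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\MF}{MF}
\DeclareMathOperator{\KHA}{KHA}
\DeclareMathOperator{\ord}{ord}

\title[The PBW theorem at every prime]{The PBW theorem for K-theoretic Hall algebras at every prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

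\begin{document}

\begin{abstract}
Let $(Q,W)$ be a quiver with potential, not necessarily symmetric, and let $R$ be any subring of $\Q$. We prove a Poincar\'e--Birkhoff--Witt theorem for the whole K-theoretic Hall algebra of $(Q,W)$ with coefficients in $R$. For $R=\Z_{(p)}$, the symmetric algebras on the generators of dimensions $e,pe,p^2e,\dots$ merge into a single factor. The decomposition comes from correspondences over the coarse moduli spaces, and we prove that no such correspondences refine it. We also show that the Grothendieck groups of the $p$-local factors, torsion included, do not depend on the weight.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Hall algebras of quivers with potential}
Let $Q$ be a finite quiver with vertex set $I$ and Euler form $\chi$, and let $W$ be a potential. For $d\in\N^I$, write $|d|$ for the total dimension and $\MM(d)$ for the stack of complex representations of dimension $d$. The K-theoretic Hall algebra \cite{KS}, \cite{P1} is built from matrix factorizations of the trace of $W$:
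\[\KHA(Q,W)=\bigoplus_{d\in\N^I}K_0\big(\MF(\MM(d),W)\big).\]
Its product uses the stack of extensions
\[\MM(e)\times\MM(f)\xleftarrow{\ \mathsf q\ }\MM(e,f)\xrightarrow{\ \mathsf p\ }\MM(e+f),\]
in which $e$ is the dimension of the subrepresentation. An integral linear form $\ell$ on $\Z^I$ defines a determinant line bundle $\det^\ell$. We normalize the product as
\[m(F\boxtimes F')=\mathsf p_*\mathsf q^*\big(F\boxtimes(F'\otimes{\det}^{-\chi(e,-)})\big).\]
This is still associative. Statements for the untwisted product are obtained by absorbing the line bundles into the factors.

Fix a stability condition $\zeta\in\mathbb R^I$, with slope $\zeta(d)/|d|$. We assume that it is \emph{generic}: $\chi(d,e)=\chi(e,d)$ whenever $d$ and $e$ have the same slope. Every quiver has such a $\zeta$, for instance one with $\Q$-linearly independent coordinates. For symmetric $Q$ one can take $\zeta=0$. Let $\X(d)\subset\MM(d)$ be the semistable locus and $X(d)$ its coarse space.

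\subsection{Known PBW theorems}
Davison--Meinhardt \cite{DM} proved a PBW theorem for rational cohomological Hall algebras and all generic $\zeta$. For symmetric $Q$, P\u adurariu \cite[Theorem 1.1]{P} constructed semi-orthogonal decompositions of the categorical Hall algebra. He refined them to a PBW theorem for the image of $\KHA(Q,W)_\Q$ in $\KHA(Q,0)_\Q$ \cite[Theorem 1.2]{P}.

Bu--P\u adurariu--Toda \cite{BPT} extended the categorical decomposition to a class of stacks containing all $\X(d)$, and they expect a finer one in rational K-theory. P\u adurariu--Toda \cite{PT3} computed the rational topological K-theory of the summands for symmetric $Q$. Zhou--Zhu \cite{ZZ} factored preprojective KHAs integrally into slope subalgebras. In this paper we decompose the slope subalgebras themselves, over any subring of $\Q$ and as far as that ring allows.

\subsection{Categories of generators}
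Fix a slope, and let $\Gamma\subset\N^I$ consist of $0$ and the vectors of that slope. For a linear form $\mu:\Z^I\to\Q$, put
\[w_\mu(d)=\mu(d)-\tfrac12\chi(d,d),\qquad \Gamma_\mu=\{d\in\Gamma:\ w_\mu(d)\in\Z\}.\]
The function $w_\mu$ is additive modulo $\Z$ on $\Gamma$, so $\Gamma_\mu$ is a monoid.

Define $\M(d)=\M_\mu(d)\subset D^b(\X(d))$ by the following condition on a complex $F$. At every point $V'\oplus V''$, with summands of dimensions $e$ and $f$ (possibly zero), the group $\C^*$ scaling $V'$ acts on the fibre of $F$ with weights in
\begin{equation}\label{window}
\big[\,w_\mu(e),\ w_\mu(e)-\chi(e,f)\,\big].
\end{equation}
The scalars then act with weight $w_\mu(d)$, so $\M(d)=0$ unless $d\in\Gamma_\mu$. For symmetric $Q$ and $\zeta=0$, these are the categories $\M(d;\delta)_w$ of \cite{P}.

Put $\mu_t=\mu+t|\cdot|$ for $t\in\Q$. In our normalization, \cite[Theorems 3.2.3 and 4.1.3]{BPT} give a semi-orthogonal decomposition
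\begin{equation}\label{sod}
D^b(\X(d))=\Big\langle m\big(\M_{\mu_{t_1}}(d_1)\otimes\dots\otimes\M_{\mu_{t_l}}(d_l)\big)\Big\rangle,
\end{equation}
indexed by nonzero $d_i\in\Gamma$ with sum $d$ and by $t_1<\dots<t_l$. The functor $m$ is fully faithful on each term, and its image is admissible and $X(d)$-linear.

\subsection{Motives}
Fix a subring $R\subset\Q$, and let $\Sigma$ be the set of primes that are not invertible in $R$. We view $\M(d)$ as a \emph{motive} over $X(d)$. Morphisms of motives are $R$-linear combinations of K-theory classes of $X(d)$-linear functors, and images of idempotents are adjoined; see Subsection \ref{motives}.

A motive $M$ determines an $R$-module $K_0(M,W)$, which equals $K_0(\MF(M,W))\otimes R$ when $M$ is a category. Any other additive invariant, such as $K_i$ or topological K-theory, can replace $K_0$. We form tensor products and symmetric powers before taking $K_0$, since the K\"unneth formula can fail \cite[Example 1.3]{ZZ}. For $M$ over $X(e)$ and $n!\in R^\times$, let $\Sym^nM\subset M^{\otimes n}$ be the image of $\frac1{n!}\sum_\sigma\operatorname{sgn}(\sigma)^{\chi(e,e)}\sigma$.

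\subsection{The PBW theorem for KHAs}
Call a nonzero $e\in\Gamma_\mu$ \emph{$R$-primitive} if $e\notin p\Gamma_\mu$ for all $p\in\Sigma$. Choose any total order on the $R$-primitive vectors.

\begin{thm}\label{thm1}
Let $Q$ be any quiver, $\zeta$ a generic stability condition, and $R\subset\Q$ any subring. For $R$-primitive $e\in\Gamma_\mu$ and $n\geq1$, there are direct summands $\F^n(e)=\F^n_\mu(e)$ of the motives $\M(ne)$ with the following properties.

\emph{(a)} For every nonzero $d\in\Gamma_\mu$, the Hall product is an isomorphism
\begin{equation}\label{pbw}
\bigoplus_{\substack{n_1e_1+\dots+n_le_l=d\\ e_1<\dots<e_l\ R\text{-primitive}}}\F^{n_1}(e_1)\otimes\dots\otimes\F^{n_l}(e_l)\xrightarrow{\ \sim\ }\M(d).
\end{equation}

\emph{(b)} If $n!\in R^\times$, then $\Sym^n\F^1(e)$ is isomorphic to $\F^n(e)$ and may replace it in \eqref{pbw}. Write $\PP(d)$ for the motive $\F^1(d)$ obtained when $R=\Q$. Then, for every $R$,
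\[\bigoplus_{n\geq0}\F^n(e)_\Q\cong\Sym\Big(\bigoplus_s\PP(se)\Big),\]
where $\F^0(e)$ is the unit and $s\geq1$ runs over the integers whose prime factors lie in $\Sigma$.

\emph{(c)} Every nonzero term on the left of \eqref{pbw} is indecomposable. A term is nonzero if and only if each $e_i$ is the dimension of a stable representation and $n_i=1$ whenever $\chi(e_i,e_i)=1$.
\end{thm}

For example, take one vertex with at least two loops, $\Gamma_\mu=\N$, and $R=\Z_{(2)}$. Then $\M(4)\cong\F^4(1)\oplus\big(\F^1(1)\otimes\F^1(3)\big)$. The first term is indecomposable, and it splits into four pieces over $\Q$.

Now consider all pairs $(e,t)$, with $e$ of any slope and $t\in\Q$, such that $e$ is $R$-primitive for $\mu_t$. Order them by decreasing slope of $e$, then by increasing $t$, and then arbitrarily.

\begin{cor}\label{cor1}
For every quiver with potential and every $R\subset\Q$, the Hall product gives an isomorphism
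\[\bigoplus_{\substack{(e_1,t_1)<\dots<(e_l,t_l)\\ n_1,\dots,n_l\geq1}}K_0\Big(\F^{n_1}_{\mu_{t_1}}(e_1)\otimes\dots\otimes\F^{n_l}_{\mu_{t_l}}(e_l),\,W\Big)\xrightarrow{\ \sim\ }\KHA(Q,W)\otimes R.\]
\end{cor}

If $\zeta\neq0$, the partial product of each slope is first extended from $\X$ to $\MM$, as in Subsection \ref{HN}.

The denominators are sharp. Let $e$ be the dimension of a stable representation, with $\chi(e,e)<0$, and suppose that $e$ is not a proper multiple in $\Gamma_\mu$. We will see that $\PP(ne)$ comes from a summand of $\M(ne)$ over $R$ if and only if $n\in R^\times$. Likewise, $\Sym^n\PP(e)$ does so if and only if $n!\in R^\times$. Thus there is no integral splitting of these motives into symmetric or divided powers.

\subsection{Dependence on the weight}
For a positive integer $k\in R^\times$, the Adams operation $\psi^k$ induces an autoequivalence $\Psi^k$ of the category of motives. It does not change the groups $K_0(-,W)$.

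\begin{thm}\label{thm2}
Let $R=\Z_{(p)}$ for any prime $p$, or let $R=\Q$.

\emph{(a)} Let $e$ be $R$-primitive in both $\Gamma_\mu$ and $\Gamma_{\mu'}$. There is a $k$ such that $\Psi^k\F^n_\mu(e)\cong\F^n_{\mu'}(e)$ for all $n$. Hence, for every potential,
\[K_0(\F^n_\mu(e),W)\cong K_0(\F^n_{\mu'}(e),W).\]
If the greatest common divisor of the coordinates of $e$ lies in $R^\times$, one can take $k=1$.

\emph{(b)} If $\Gamma_\mu=\Gamma_{\mu'}$, then $K_0(\M_\mu(d),W)\cong K_0(\M_{\mu'}(d),W)$ for all $d$ and $W$.
\end{thm}

P\u adurariu--Toda \cite{PT3} proved a version of (b) for the ranks of topological K-theory, and raised the question for algebraic K-theory.

\subsection{Past and future work}
Rational decompositions of the motives of such categories first appear in \cite{P2}, and primitive classes for $\C^3$ are studied in \cite{PT1}. The embedding into framed moduli spaces is inspired by \cite{PT2}. Our motives are a K-theoretic form of those of Corti--Hanamura \cite{CH}. We analyse them through local intersection forms, as in the theory of parity sheaves \cite{JMW}, together with a nilpotence argument in the style of Rost \cite{VZ}. Proposition \ref{order} is a variant of the degree bound in zonotopal algebra \cite{HR}.

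The grouping of degrees $e,pe,p^2e,\dots$ is familiar from tensor algebras in characteristic $p$ \cite{SW}, \cite{BS}, \cite[Theorem 4.3]{LLW}. Adams operations have been used to change a Brauer class in \cite{AS} and \cite{Ma}.

Two questions remain open here. For a torus preserving $W$, we obtain Theorem \ref{thm1} only after completing at the augmentation ideal. Also, when $k\neq1$ we compare only the groups $K_0$, and only one prime at a time.

\subsection{Structure of the paper}
Section \ref{s2} contains the geometric input and defines motives. In Section \ref{s3} we compute local invariants of motives and show that they detect isomorphisms. Theorem \ref{thm1} and Corollary \ref{cor1} are proved in Section \ref{s4}, and Theorem \ref{thm2} in Section \ref{s5}.

\section{Notations and preliminaries}\label{s2}

\subsection{Notations}
Categories are pretriangulated dg categories over $\C$, functors are derived, and $X$-linear means $\operatorname{Perf}(X)$-linear. We write $w=w_\mu$. A statement about a fixed $d$ compares only finitely many slopes, so we may take $\zeta$ rational when proving it.

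\subsection{Local models}\label{local}

\subsubsection{}
Let $x$ be a point of $X(d)$, not necessarily closed. Let $\OO_x$ be the strict henselization at $x$, and $K$ its residue field. Over $\OO_x$, the stack $\X(d)$ has a unique closed point. It is a sum $V=S_1\oplus\dots\oplus S_n$ of stable representations over $K$, possibly with repetitions. Put $a_i=\dim S_i$ and
\[c_{ij}=c_{ji}=-\chi(a_i,a_j)=\dim\Ext^1(S_i,S_j)-\dim\Hom(S_i,S_j).\]
Let $H\subset G=\operatorname{Aut}(V)$ be the maximal torus scaling the summands, with characters $z_1,\dots,z_n$. Define a representation $N$ of $G$ by
\[\Ext^1(V,V)=N\oplus K^{\dim\overline{\{x\}}}.\]
The weights of $N$ are symmetric under negation.

Apply Luna's slice theorem \cite{Lu} at a closed point of $\overline{\{x\}}$ with the same decomposition type. \'Etale locally over $X(d)$, it identifies $\X(d)$ with the quotient of the space of self-extensions by the automorphism group. In particular, over the completion of $\OO_x$, our stack is the base change of $N/G$ to the completion of $N/\!\!/G$ at the origin. The closed fibre is given by the nullcone.

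We use the same notation for a point $y$ of a product $\prod_rX(e_r)$. Automorphisms and extensions are then taken within each factor, and we set $c_{ij}=0$ when $S_i$ and $S_j$ belong to different factors.

\subsubsection{}
Call a vector \emph{stable} if it is the dimension of a stable representation.

\begin{prop}\label{roots}
Let $s\geq2$. Then $sa$ is stable if and only if $a$ is stable and $\chi(a,a)<0$.
\end{prop}

\begin{proof}
Suppose that $a$ is not stable. Having a subrepresentation of a given dimension is a closed condition. By irreducibility, there is a single $e\neq0,a$, of slope at least that of $a$, such that every representation of dimension $a$ has a subrepresentation of dimension $e$. By \cite[Theorem 3.3]{Sc}, this is equivalent to the existence of $V',V''$ of dimensions $e,a-e$ with $\Ext^1(V',V'')=0$. Taking $s$-fold sums gives the same property for $se$ and $sa$. So $sa$ is not stable.

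If $S$ is stable of dimension $a$, the local model at $S^{\oplus s}$ is the quiver with one vertex and $1-\chi(a,a)$ loops. Its general representation of dimension $s$ is simple exactly when there are at least two loops.
\end{proof}

A \emph{partition} of $d$ is a multiset $A=(a_1,\dots,a_n)$ of nonzero elements of $\Gamma_\mu$ with sum $d$. Let $X_A\subset X(d)$ be the locus of sums of pairwise non-isomorphic stable representations of dimensions $a_i$. Call $A$ \emph{admissible} if $X_A\neq\emptyset$. For stable $a$ we have $\dim X(a)=1-\chi(a,a)$. So $A$ is admissible exactly when its parts are stable and no part with $\chi(a,a)=1$ is repeated.

In that case $X_A$ is the quotient of an open subset of the irreducible variety $\prod_iX(a_i)$ by the free action of the group permuting equal parts. Let $x_A$ be its generic point.

\subsection{Windows}

\subsubsection{}
Let $\ee=(e_1,\dots,e_l)$ be an ordered partition of $d$. We call
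\[\M(\ee)=\M(e_1)\otimes\dots\otimes\M(e_l)\]
a \emph{window}. It is $X(d)$-linear through the finite direct sum map $\prod_rX(e_r)\to X(d)$.

The theorem of \cite{BPT} also applies to products of the stacks $\X(e)$ and to their \'etale base changes over the coarse space. A semi-orthogonal decomposition whose terms are contained in those of another one coincides with it. Hence the description by weights is compatible with products and with \'etale base change.

In a local model and for $J\subset\{1,\dots,n\}$, put $a_J=\sum_{i\in J}a_i$ and $c(J)=\sum_{i\in J,\,j\notin J}c_{ij}$. Call a monomial $z^b$ \emph{allowed} if
\begin{equation}\label{allowed}
w(a_J)\leq\sum_{i\in J}b_i\leq w(a_J)+c(J)\quad\text{for all }J.
\end{equation}
For a product, impose this in each factor.

By \cite[Section 2]{HLS} and \cite[Section 2]{P}, the window of a linear model is generated by the bundles $\OO\otimes L$, where $L$ is an irreducible representation of $G$ with allowed weights. For one factor, this condition on $L$ says that its highest weight $\xi$ satisfies
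\begin{equation}\label{zono}
\xi+\rho\in\delta+Z,\qquad \delta_i=\mu(a_i)-\tfrac12\chi(a_i,d),\qquad Z=\tfrac12\sum_{\beta}[0,\beta].
\end{equation}
Here $\rho$ is half the sum of the positive roots, and $\beta$ runs over the weights of $N$.

\begin{prop}\label{algebra}
Over the henselization of $X(d)$ at any point $x$, a window is equivalent to $\operatorname{Perf}(\Lambda)=D^b(\Lambda\text{-}\mathrm{mod})$ for a finite algebra $\Lambda$. Over $\OO_x$, its Grothendieck group is free on the bundles $\OO\otimes L$ above, taken for all geometric points $y$ of $\prod_rX(e_r)$ over $x$.
\end{prop}

\begin{proof}
The bundles $\OO\otimes L$ exist and generate after a finite \'etale extension of the henselization. The direct image $\mathcal T$ of their sum generates over the henselization itself. The functor $\Hom(\mathcal T,-)$ is exact, so the window is $\operatorname{Perf}(\Lambda)$ for the finite algebra $\Lambda=\End(\mathcal T)$.

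A finite $\Lambda$-module $P$ equals $\Hom(\mathcal T,P\otimes_\Lambda\mathcal T)$, with the underived tensor product. The stack is regular and the window is admissible, so $P$ is perfect. Over $\OO_x$, the bundles $\OO\otimes L$ are pairwise non-isomorphic and have local endomorphism rings, by Nakayama's lemma. They therefore give the indecomposable projective modules.
\end{proof}

\subsubsection{}
We next record two functorial properties.

\begin{prop}\label{hall}
The Hall product restricts to a functor $m:\M(\ee)\to\M(d)$. It has an $X(d)$-linear right adjoint $\Delta$.
\end{prop}

\begin{proof}
For the first claim we may take $l=2$ and work on a linear model. A component of the stack of extensions is given by a decomposition $\{1,\dots,n\}=J_1\sqcup J_2$. Let $N'$ be the space of extensions $\bigoplus_{i\in J_1,j\in J_2}\Ext^1(S_i,S_j)$. Write $\rho',\delta',Z'$ for the data \eqref{zono} of the Levi subgroup, with the determinant twist included in $\delta'$.

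Take a generator of highest weight $\xi$, so that $\xi+\rho'\in\delta'+Z'$. By the Koszul resolution and the Borel--Weil--Bott theorem \cite[Section 3.2]{HLS}, its product is built from bundles whose $\rho$-shifted highest weights are Weyl conjugates of
\[\xi+\rho-\sigma=(\xi+\rho')+\big(\rho-\rho'-\tfrac12\det N'\big)+\big(\tfrac12\det N'-\sigma\big).\]
Here $\sigma$ is a partial sum of the weights of $N'$. The middle term has coordinates $-\frac12\chi(a_i,e_2)$ on $J_1$ and $\frac12\chi(e_1,a_j)$ on $J_2$, so it equals $\delta-\delta'$. The last term lies in $\sum_{\beta\in N'}[-\beta/2,\beta/2]$, whose sum with $Z'$ is $Z$. This gives \eqref{zono}.

The functor $\mathsf p^!$ preserves $D^b$. The map $\mathsf q$ is a vector bundle modulo a unipotent group, and a central cocharacter has positive weights on that bundle. Hence the part of $\mathsf q_*\mathsf p^!F$ of any fixed central weight is coherent. Take the relevant weight, undo the twist, and apply the right adjoint of the inclusion of $\M(\ee)$. This defines $\Delta$. It is linear because $\operatorname{Perf}(X(d))$ is rigid.
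\end{proof}

Let $Y(d)$ parametrize pairs $(V,s)$, where $s\in\bigoplus_{i\in I}V_i$ generates $V$ in the abelian category of semistable representations of the given slope. It is a smooth variety, projective over $X(d)$ \cite{ER}.

\begin{prop}\label{framed}
The pullback $\M(d)\to D^b(Y(d))$ has an $X(d)$-linear left inverse.
\end{prop}

\begin{proof}
Let $\mathcal V\to\X(d)$ be the vector bundle of all pairs $(V,s)$. Its Kempf--Ness strata are indexed by the dimension $e$ of the subobject $V'$ generated by $s$, and $Y(d)$ is the open stratum. The centre of a stratum consists of the pairs $(V'\oplus V'',s)$, with $\C^*$ scaling $V''$. The normal bundle has class $V''-R\Hom(V',V'')$, so its determinant has weight $\eta_e=|d-e|-\chi(e,d-e)$.

For each unstable stratum, choose $\eta_e$ consecutive integers. By \cite[Theorem 2.10]{HL}, the complexes whose weights on the centres lie in these sets form a subcategory $\mathcal G\subset D^b(\mathcal V)$ which restricts isomorphically to $D^b(Y(d))$. Since $\eta_e\geq1-\chi(e,d-e)$, condition \eqref{window} lets us choose $\mathcal G$ to contain the pullback of $\M(d)$. The left inverse is
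\[D^b(Y(d))\cong\mathcal G\to D^b(\X(d))\to\M(d),\]
that is, restriction to the zero section followed by projection.
\end{proof}

\subsection{Motives and matrix factorizations}\label{motives}

\subsubsection{}
Let $X$ be quasi-projective. Consider the $X$-linear retracts of categories $D^b(Y)$, where $Y$ is smooth over $\C$ and projective over $X$. Windows are such retracts, by Proposition \ref{framed}. Put
\[\Hom(\A,\A')=K_0\big(\operatorname{Fun}_X(\A,\A')\big)\otimes R.\]
The category of \emph{motives} over $X$ is the idempotent completion of this additive category. Motives can be restricted to open subsets, multiplied externally, and pushed forward along finite maps. A \emph{window motive} is a summand of a finite sum of windows.

By \cite[Theorem 1.1.3]{BNP}, linear functors $D^b(Y)\to D^b(Y')$ are the same as bounded coherent complexes on the derived fibre product. Therefore
\[\Hom(D^b(Y),D^b(Y'))=G_0(Y\times_XY')\otimes R,\]
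and composition is convolution. For $Z\subset X$ closed with complement $U$, localization in G-theory gives an exact sequence
\begin{equation}\label{loc}
\Hom_Z(M,M')\to\Hom(M,M')\to\Hom(M_U,M'_U)\to0.
\end{equation}
The first group is defined by the functors that vanish over $U$. It is a summand of $G_0(-)\otimes R$ of the preimage of $Z$ in $Y\times_XY'$.

\subsubsection{}
Let $W$ be a function on $X$. Take the category of modules in $\A$ over the Koszul algebra of $W$, and divide by the thick subcategory generated by the free modules. Call the result $\MF(\A,W)$. If $\A$ is the derived category of one of our smooth stacks, this is the singularity category of the derived zero fibre, as in \cite{P}.

The construction is exact in linear functors, and it preserves linear semi-orthogonal decompositions. Thus $\A\mapsto K_0(\MF(\A,W))\otimes R$ extends to an additive functor $K_0(-,W)$ on motives. The same holds for every invariant that is additive on exact triangles of functors.

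\section{Local invariants of motives}\label{s3}

\subsection{Orders of vanishing}
Let $f\neq0$ be a Laurent polynomial in $z_1,\dots,z_n$. Write $\ord f$ for its order of vanishing at $(1,\dots,1)$. Its \emph{$J$-width} is the difference between the largest and smallest total degree of its monomials in the variables $z_i$, $i\in J$.

\begin{prop}\label{order}
Let $c_{ij}=c_{ji}$ be integers of any sign. Suppose that $f\neq0$ has $J$-width at most $c(J)$ for every $J$. Then $\ord f\leq\sum_{i<j}c_{ij}$. If equality holds, then $c_{ij}\geq0$ for all $i<j$, and $f$ is a scalar times a monomial times $\prod_{i<j}(z_j-z_i)^{c_{ij}}$.
\end{prop}

\begin{proof}
Widths add under products. So if $z_j-z_i$ divides $f$, we may divide by it and lower $c_{ij}$ by one. Assume then that no such factor divides $f$.

We use induction on $n$. For $n=1$ the width is zero, and $f$ has a single term. For $i\neq j$, setting $z_i=z_j$ gives a nonzero polynomial. It satisfies the hypothesis with $i$ and $j$ merged and their coefficients added. Hence
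\[\ord f\leq\sum_{u<v}c_{uv}-c_{ij}.\]
If some $c_{ij}>0$, the desired inequality is strict. Otherwise, since $c(\{i\})\geq0$ for all $i$, every $c_{ij}$ vanishes. Then $f$ has a single term.
\end{proof}

\subsection{Intersection forms}
For a linear category $\A$ and $x\in X$, let $K_x(\A)$ be the Grothendieck group of $\A$ over $\OO_x$, tensored with $R$. Let $K^c_x(\A)$ be the corresponding group for objects supported on the closed fibre. Both extend to additive functors on motives. Define
\[\Phi_x(M)=\operatorname{image}\big(K_x^c(M)\to K_x(M)\big).\]
The Euler form $\sum_i(-1)^i\operatorname{length}\Ext^i$ is defined as soon as one argument is supported on the closed fibre. It therefore descends to $\Phi_x(\A)$. For a window, Proposition \ref{algebra} identifies an element of $K_x$ with its characters at the points $y$ over $x$.

\begin{prop}\label{phi}
The module $\Phi_x(\M(\ee))$ has an orthonormal basis
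\[\kappa_y=\prod_iz_i^{w(a_i)}\prod_{i<j}(z_j-z_i)^{c_{ij}}.\]
Here $y$ runs over the geometric points over $x$ that are generic in some product $X_{A_1}\times\dots\times X_{A_l}$, with $A_r$ an admissible partition of $e_r$.
\end{prop}

\begin{proof}
Fix any $y$ over $x$. By the Hilbert--Mumford criterion, the nullcone is a finite union of sets $G\cdot N^{\lambda>0}$ with $\lambda$ a generic cocharacter of $H$. Each $N^{\lambda>0}$ is stable under a Borel subgroup $B$ and has dimension $\frac12(\dim N-\dim N^H)$. So the codimension of the nullcone is at least
\[\dim N^H+\tfrac12(\dim N-\dim N^H)-\dim G/B=\dim N^H+\sum_{i<j}c_{ij}.\]

Let $f\neq0$ be the character at $y$ of an element of $\Phi_x$. The equivariant Chern character of a sheaf vanishes in degrees below the codimension of its support. Hence $\ord f\geq\dim N^H+\sum_{i<j}c_{ij}$. On the other hand, the monomials of $f$ are allowed, so Proposition \ref{order} applies. We conclude that $N^H=0$, that $c_{ij}\geq0$ for $i<j$, and that $f$ is a multiple of $z^b\prod_{i<j}(z_j-z_i)^{c_{ij}}$.

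Suppose that $S_i\cong S_j$ for two indices $i\neq j$ in the same factor. Then $\dim\Ext^1(S_i,S_i)=c_{ij}+1>0$. So $N$ contains the representation $\mathfrak{sl}$ of the multiplicity space, which contradicts $N^H=0$. Thus $G=H$. The equality $N^H=0$ now says that $y$ is generic among points of its decomposition type. Finally, \eqref{allowed} for $J=\{i\}$ forces $b_i=w(a_i)$. Hence $a_i\in\Gamma_\mu$ and $f\in R\kappa_y$.

Conversely, let $y$ be as in the statement. Write $N=N^+\oplus N^-$, where $N^-$ has the weights $z_j/z_i$ with $i<j$. Then $N^+$ lies in the nullcone, and $\kappa_y$ is the class of a twist of $\OO_{N^+}$. The terms of its Koszul resolution are the monomials obtained by expanding $\kappa_y$. They are allowed, since $w(a_J)=\sum_{i\in J}w(a_i)+\sum_{i<j\in J}c_{ij}$. The self-extensions of this sheaf are
\[\big(\Sym(N^+)^\vee\otimes{\textstyle\bigwedge} N^-\big)^H=K,\]
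because all the weights involved lie in an open half-space. So $\kappa_y$ has norm one. Different points $y$ are orthogonal.
\end{proof}

In particular, $\Phi_x(\M(d))=0$ unless $x=x_A$ with $A$ admissible. In that case it has rank one, with generator $\kappa_A$ defined up to sign. We obtain ring homomorphisms
\[\omega_A:\End(\M(d))\to R,\qquad \phi(\kappa_A)=\omega_A(\phi)\kappa_A.\]
Since $\kappa_y$ is an external product, $\phi_1\otimes\dots\otimes\phi_l$ multiplies it by $\prod_r\omega_{A_r}(\phi_r)$.

For a partition $A=(a_1,\dots,a_n)$, let $\nu_{\ee}(A)$ be the number of ordered decompositions $\{1,\dots,n\}=J_1\sqcup\dots\sqcup J_l$ with $a_{J_r}=e_r$. If $A$ is admissible, these decompositions index the points $y$ over $x_A$.

\begin{prop}\label{mphi}
The maps $\Phi_x(m)$ and $\Phi_x(\Delta)$ are transposes. For $y$ over $x_A$ we have $m(\kappa_y)=\pm\kappa_A$. In particular, $\omega_A(m\Delta)=\nu_{\ee}(A)$.
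\end{prop}

\begin{proof}
The first claim follows from adjunction and orthonormality. At $x_A$ the group $G$ is a torus, so each component of $\mathsf p$ is the inclusion of a linear subspace. Pushforward multiplies characters by $\prod(1-z_i/z_j)^{-\chi(a_i,a_j)}$, over the pairs in which $i$ lies in an earlier block than $j$. The determinant twist turns this factor into $\prod(z_j-z_i)^{-\chi(a_i,a_j)}$.
\end{proof}

\subsection{Nilpotence}

\begin{prop}\label{nil}
Let $M$ be a window motive, $U\subset X(d)$ an open subset, and $\phi\in\End(M_U)$. If $\Phi_x(\phi)=0$ for all $x\in U$, then $\phi$ is nilpotent.
\end{prop}

\begin{proof}
Extending $\phi$ by zero, we may assume that $M$ is a sum of windows. Let $U'\subset U$ be a maximal open subset over which $\phi$ is nilpotent. Suppose that $Z=U\setminus U'$ is nonempty, and let $x$ be a generic point of $Z$. By \eqref{loc}, some power $\phi^h$ is the image of a class $\alpha\in\End_Z(M_U)$.

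Consider the group of germs of $\End_Z$ at $x$. It is a summand of the G-theory of the fibre of $Y\times_XY$ over $x$, so it can be computed over the henselization. By Proposition \ref{algebra} and d\'evissage, it is the Grothendieck group of finite-dimensional bimodules over the $k(x)$-algebra $\Lambda\otimes k(x)$, tensored with $R$. This group injects into the corresponding group over $K$. Over $K$, the simple bimodules are tensor products of simple modules. Consequently a germ is determined by the map $K_x(M)\to K^c_x(M)$ that it induces.

Let $\iota:K^c_x(M)\to K_x(M)$ be the natural map. By assumption $\iota\phi=0$. Also, $\phi^h$ acts on $K^c_x(M)$ as $\alpha\iota$. So $\phi^{h+1}\alpha$ induces the map $\alpha\iota\phi\alpha=0$, and it therefore vanishes over a neighbourhood $U''$ of $x$. As it is a class supported on $Z$, it vanishes over $U'\cup U''$. Then $\phi^{2h+1}=0$ over $U'\cup U''$, which contradicts maximality.
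\end{proof}

\begin{cor}\label{crit}
Let $M,M'$ be window motives and let $U$ be open.

\emph{(a)} If $\Phi_x(M)=0$ for all $x\in U$, then $M_U=0$.

\emph{(b)} Let $f:M\to M'$ and $g:M'\to M$. If $\Phi_x(f)$ and $\Phi_x(g)$ are bijective for all $x\in U$, then $f$ is an isomorphism over $U$.
\end{cor}

\begin{proof}
For (a), apply Proposition \ref{nil} to the identity. For (b), the module $\bigoplus_{x\in U}\Phi_x(M)$ is free of finite rank. The characteristic polynomial $P$ of $gf$ on it has invertible constant term, and $P(gf)$ is nilpotent over $U$. So $gf$ is invertible over $U$. The same argument applies to $fg$.
\end{proof}

\section{The PBW theorem for KHAs}\label{s4}

\subsection{Construction of the factors}
Every nonzero $a\in\Gamma_\mu$ is uniquely of the form $se$, where $e$ is $R$-primitive and the prime factors of $s$ lie in $\Sigma$. For a partition $A$, let $A^\flat$ be obtained by replacing each part $se$ with $s$ copies of $e$. We say that $A$ and $A'$ are in the same \emph{class} if $A^\flat=A'^\flat$.

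\begin{prop}\label{idem}
Let $B$ be a partition of $d$ into $R$-primitive vectors. There is an idempotent $\epsilon_B\in\End(\M(d))$ such that $\omega_A(\epsilon_B)=1$ if $A^\flat=B$, and $\omega_A(\epsilon_B)=0$ otherwise.
\end{prop}

\begin{proof}
We first show that if $\omega_A\equiv\omega_{A'}$ modulo a maximal ideal of $R$, then $A^\flat=A'^\flat$. Suppose that the ideal is $pR$ with $p\in\Sigma$. The number $\nu_{\ee}(A)$ is the coefficient of $u_1^{e_1}\cdots u_l^{e_l}$ in
\[\prod_i\big(u_1^{a_i}+\dots+u_l^{a_i}\big),\]
where each $u_r$ is a tuple of variables indexed by $I$. Modulo $p$, it does not change when $p$ equal parts are replaced by their sum. This operation also preserves $A^\flat$.

By repeating it, we reach partitions $\bar A$ and $\bar A'$ in which all multiplicities are less than $p$. By Proposition \ref{mphi}, $\nu_{\ee}(\bar A)\equiv\nu_{\ee}(\bar A')$ for all $\ee$. If $\ee$ is an ordering of $\bar A$, then $\nu_{\ee}(\bar A)$ is the product of the factorials of the multiplicities, which is prime to $p$. So $\bar A'$ refines $\bar A$, and by symmetry they are equal. For $R=\Q$, the last step applies directly to $A$ and $A'$.

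Now let $A^\flat\neq A'^\flat$. The ideal $\omega_A(\ker\omega_{A'})$ contains all the differences $\omega_A(\phi)-\omega_{A'}(\phi)$, so it is the whole of $R$. Choose $\phi_{A,A'}$ on which $\omega_A$ is $1$ and $\omega_{A'}$ is $0$. The element
\[1-\prod_{A^\flat=B}\Big(1-\prod_{A'^\flat\neq B}\phi_{A,A'}\Big),\]
with products over admissible partitions, has the required values. The common kernel of the $\omega_A$ is a nil ideal by Proposition \ref{nil}, and idempotents lift modulo nil ideals.
\end{proof}

Define $\F^n(e)\subset\M(ne)$ as the image of $\epsilon_B$ for $B=(e,\dots,e)$. By Corollary \ref{crit}, different choices of idempotent give isomorphic motives.

\begin{proof}[Proof of Theorem \ref{thm1}, parts \emph{(a)} and \emph{(b)}]
Let $B$ be the partition containing $n_r$ copies of $e_r$, and let $\F_B$ be the corresponding term of \eqref{pbw}. The modules $\Phi_x(\F_B)$ are spanned by those $\kappa_y$ for which $A_r^\flat=(e_r,\dots,e_r)$ for all $r$. The $e_r$ are distinct, so different $A_r$ have no part in common. Their union $A$ is therefore admissible, with $A^\flat=B$, and $y$ lies over $x_A$. Conversely, an admissible $A$ with $A^\flat=B$ determines $y$, because a part $se_r$ must go to the $r$th factor.

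So $\Phi_x$ of either side of \eqref{pbw} has rank one at each $x_A$ and is zero elsewhere. By Proposition \ref{mphi}, the Hall product acts on these modules by $\pm1$. So does the map in the other direction, given by $\Delta$ followed by the projections. Corollary \ref{crit} proves (a).

Let $n!\in R^\times$ and $A=(e,\dots,e)$. Then $A$ is the only partition in its class. If $e$ is not stable, both motives in (b) vanish. If $\chi(e,e)=1$ and $n\geq2$, then $\F^1(e)^{\otimes n}$ has a single basis vector, fixed by all permutations. Its sign part is zero, so again both motives vanish.

In the remaining cases, the basis vectors of $\F^1(e)^{\otimes n}$ lie over $x_A$ and are permuted simply transitively. The formula in the proof of Proposition \ref{mphi} gives
\[m(\kappa_{\sigma y})=\operatorname{sgn}(\sigma)^{\chi(e,e)}m(\kappa_y).\]
Hence $\Phi_{x_A}(\Sym^n\F^1(e))$ is spanned by $\Delta\kappa_A$, and $m\Delta\kappa_A=n!\,\kappa_A$. By Corollary \ref{crit}, $\epsilon_Am$ is an isomorphism onto $\F^n(e)$. The same computation shows that the proof of (a) works with $\Sym^n\F^1(e)$ in place of $\F^n(e)$.

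For $R=\Q$ we obtain $\M(d)_\Q\cong\bigoplus_A\PP_A$. Here $\PP_A$ is the product of symmetric powers of the $\PP(a)$ prescribed by $A$, and $\Phi_x(\PP_A)$ can be nonzero only at $x_A$. For general $R$, Corollary \ref{crit} shows that $\epsilon_B$ maps $\bigoplus_{A^\flat=B}\PP_A$ isomorphically onto the rationalization of its image. Taking $B=(e,\dots,e)$ completes (b).
\end{proof}

\subsection{Indecomposability}
Let $R=\Z_{(p)}$. Call an admissible partition \emph{reduced} if no part $a$ with $\chi(a,a)<0$ occurs $p$ or more times. A class contains at most one reduced partition. Indeed, suppose that $e$ occurs $n$ times in $A^\flat$. If $\chi(e,e)<0$, the multiplicities of the parts $p^re$ must be the base $p$ digits of $n$. If $\chi(e,e)\geq0$, only $e$ itself can occur, by Proposition \ref{roots}.

\begin{prop}\label{localring}
Let $R=\Z_{(p)}$. If $A^\flat=A'^\flat$, then $\omega_A\equiv\omega_{A'}$ modulo $p$. Every nonzero $\F_B$ has a local endomorphism ring.
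\end{prop}

\begin{proof}
Let $\epsilon\in\End(\M(d))$ be a nonzero idempotent. Among the $A$ with $\omega_A(\epsilon)=1$, choose one with $\dim X_A$ maximal. We claim that $A$ is reduced.

Let $Z$ be the union of the closures of the $X_{A'}$ with $\omega_{A'}(\epsilon)=1$. By Corollary \ref{crit} and \eqref{loc}, $\epsilon$ comes from $\End_Z$. The point $x=x_A$ is generic in $Z$, so $\epsilon$ maps $K_x(\M(d))$ into $\Phi_x=R\kappa_A$. Write
\[\epsilon(f)=\lambda(f)\kappa_A,\qquad\text{so that }\lambda(\kappa_A)=1.\]

Suppose that $a_1=\dots=a_p=a$ with $\chi(a,a)<0$. The description of $X_A$ as a free quotient gives a Galois automorphism $\sigma$ of $\OO_x$ which permutes $S_1,\dots,S_p$ cyclically and fixes the other summands. It commutes with $\epsilon$. It acts on $K_x(\M(d))$, the span of the allowed monomials, by permuting $z_1,\dots,z_p$.

Work modulo $p$. Then $\kappa_A$ is $\sigma$-invariant, and hence so is $\lambda$. Since $\chi(a,a)<0$, we can write $\kappa_A=Dh$ with $D=\prod_{i<j\leq p}(z_j-z_i)$. Both $D$ and $h$ are invariant. No monomial of $D$ is fixed by $\sigma$, so $D=\sum_{r=0}^{p-1}\sigma^r(u)$ for some $u$. Thus
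\[\kappa_A=\sum_{r=0}^{p-1}\sigma^r(uh)\]
has no fixed monomial either. It is therefore a combination of sums over orbits of $p$ allowed monomials. The invariant functional $\lambda$ vanishes modulo $p$ on each such sum. This contradicts $\lambda(\kappa_A)=1$ and proves the claim.

By Corollary \ref{crit}, $\F_B$ is isomorphic to the image of $\epsilon_B$. If $\epsilon_B$ were a sum of two nonzero orthogonal idempotents, both would take the value $1$ on the unique reduced partition in the class of $B$. This is impossible, so $\F_B$ is indecomposable.

If the $\omega_A$ with $A^\flat=B$ were not all congruent modulo $p$, the construction in Proposition \ref{idem} would give a nontrivial idempotent of $\End(\F_B)$. So they are congruent. By Corollary \ref{crit}, an endomorphism of $\F_B$ is invertible exactly when their common residue is nonzero. Hence $\End(\F_B)$ is local.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}, part \emph{(c)}]
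Let $R$ be arbitrary. One passes from $A$ to $A^\flat$ by repeatedly replacing a part $pa$, with $p\in\Sigma$ and $a\in\Gamma_\mu$, by $p$ copies of $a$. Each step preserves admissibility, by Proposition \ref{roots}. So $\F_B\neq0$ exactly when $B$ is admissible, which is the stated criterion.

Let $\epsilon$ be an idempotent of $\M(d)$. For $p\in\Sigma$ we have $R\subset\Z_{(p)}$. By Proposition \ref{localring}, no step changes $\omega_A(\epsilon)\in\{0,1\}$. Hence $\omega_A(\epsilon)$ is constant on classes. By Corollary \ref{crit}(a), the only idempotents of $\F_B$ are $0$ and $1$.
\end{proof}

It follows that, for admissible $A$, the motive $\PP_A$ comes from a summand over $R$ exactly when $A$ is the only admissible partition in its class. The cases $A=(ne)$ and $A=(e,\dots,e)$ give the sharpness statements of the introduction.

\subsection{The whole Hall algebra}\label{HN}
By \cite[Theorem 2.10]{HL}, the restriction $D^b(\MM(d))\to D^b(\X(d))$ has a section $\jmath_d$ which is linear over the invariant functions. We use it to extend classes from the semistable locus.

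\begin{proof}[Proof of Corollary \ref{cor1}]
By \eqref{sod} and Theorem \ref{thm1}(a), it suffices to show that the maps $m\circ(\jmath_{d_1}\otimes\dots\otimes\jmath_{d_l})$ give an isomorphism
\[\bigoplus_\tau K_0\big(\MF(\X_\tau,W)\big)\to K_0\big(\MF(\MM(d),W)\big).\]
Here $\tau=(d_1,\dots,d_l)$ runs over the Harder--Narasimhan types, and $\X_\tau=\prod_r\X(d_r)$.

Order the types linearly, refining the inclusion order of their polygons. If a representation has a filtration of type $\tau$, then either it is the Harder--Narasimhan filtration or the representation has a strictly larger polygon. So the union $\mathcal U_\tau$ of the strata of types at most $\tau$ is open, and the stratum $\mathcal S_\tau$ is closed in it. Moreover, over $\mathcal U_\tau$ our map for $\tau$ is, up to a line bundle, pullback to $\mathcal S_\tau$ followed by pushforward.

By \cite[Theorem 2.10 and Amplification 2.11]{HL}, $D^b(\mathcal U_\tau)$ has a semi-orthogonal decomposition into the images of the weight components of $D^b(\X_\tau)$ and a category that restricts isomorphically to $D^b(\mathcal U_\tau\setminus\mathcal S_\tau)$. It is linear over the invariant functions. This gives exact sequences
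\[0\to K_0(\MF(\X_\tau,W))\to K_0(\MF(\mathcal U_\tau,W))\to K_0(\MF(\mathcal U_\tau\setminus\mathcal S_\tau,W))\to0.\]
The claim follows by induction on $\tau$.
\end{proof}

\subsection{Torus actions and gradings}
Let a torus $T$ scale the arrows, and let $\mathfrak i\subset K_0(BT)\otimes R$ be the augmentation ideal. The subcategories in Section \ref{s2} are $T$-stable, so their decompositions descend to the quotients by $T$ \cite{El}. We can therefore define motives over $X(d)/T$, using $G_0^T$ in place of $G_0$.

For a torus one has $G_0^T/\mathfrak iG_0^T=G_0$ \cite{Me}. So the morphisms between equivariant windows reduce modulo $\mathfrak i$ to the non-equivariant ones. After $\mathfrak i$-adic completion, idempotents lift and invertibility is detected modulo $\mathfrak i$. Thus Theorem \ref{thm1} holds for the completed equivariant motives. If $T$ preserves $W$, it decomposes the $\mathfrak i$-adic completion of the equivariant K-theory of $\MF(\M(d),W)$.

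Suppose instead that $T=\C^*$ scales $W$ with weight one, as happens for tripled quivers. The basic character of $T$ acts on graded matrix factorizations by an even shift, so $\mathfrak i$ acts by zero on their additive invariants. Theorem \ref{thm1} therefore applies to graded Hall algebras of this kind, including preprojective ones, without any completion.

\section{Dependence on the weight}\label{s5}

\subsection{Adams operations}
Let $k\in R^\times$ be a positive integer. For $Z$ closed in a smooth quasi-projective variety $Y$, the operation $\psi^k$ acts on $K_0^Z(Y)\otimes R=G_0(Z)\otimes R$. We use the following facts from \cite{So}.
\begin{enumerate}
\item The operation $\psi^k$ is multiplicative and commutes with pullback.
\item It acts by powers of $k$ on the quotients of a finite filtration.
\item Let $\theta^k$ be Bott's class. The operator $\theta^k(\Omega_Y)^{-1}\psi^k$ on $G_0(Z)\otimes R$ is independent of $Y$ and commutes with projective pushforward.
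\end{enumerate}
For a correspondence $c$ from $Y$ to $Y'$, put $\Psi^kc=\theta^k(\Omega_Y)^{-1}\psi^kc$, with $\psi^k$ computed on $Y\times Y'$. By (2), $\Psi^k$ is bijective. By (1) and (3), it preserves convolution, external products and pullback correspondences, and
\begin{equation}\label{adams}
\psi^k(c_*a)=(\Psi^kc)_*\psi^ka.
\end{equation}
Thus $(Y,\epsilon)\mapsto(Y,\Psi^k\epsilon)$ is an autoequivalence of the category of motives. It commutes with restriction to open subsets, tensor products and symmetric powers.

\begin{prop}\label{psi}
There is an isomorphism $K_0(M,W)\cong K_0(\Psi^kM,W)$.
\end{prop}

\begin{proof}
Let $Y_0$ be the derived zero fibre of $W$. The group $K_0(\MF(Y,W))$ is the quotient of $G_0(Y_0)$ by the classes of perfect complexes. We check that $\psi^k$ preserves the span of these classes.

On a component where $W=0$, the classes vanish. On the other components, $Y_0$ is a principal divisor, and $\psi^k[\OO_{Y_0}]=k[\OO_{Y_0}]$ by pullback from $\mathbb A^1$. A vector bundle $F$ on $Y_0$ is pulled back from a smooth quasi-projective variety $B$. Applying (1) and (3) to $Y_0\subset Y\times B$ gives $\psi^k(F\cdot[\OO_{Y_0}])=k\,\psi^k(F)\cdot[\OO_{Y_0}]$, as required.

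By (2), $\psi^k$ satisfies a polynomial equation with invertible constant term. So it induces an automorphism of the quotient. By \eqref{adams}, this automorphism carries the image of $\epsilon$ onto that of $\Psi^k\epsilon$.
\end{proof}

\subsection{Comparison of the factors}
From now on $R=\Z_{(p)}$ or $\Q$. Put $w'=w_{\mu'}$. Note that
\begin{equation}\label{mult}
kw(ne)-w'(ne)=n\big(kw(e)-w'(e)\big)-(k-1)\tbinom n2\chi(e,e).
\end{equation}
Let $g(e)$ be the greatest common divisor of the coordinates of $e$. If $k$ is odd, the last term of \eqref{mult} is divisible by $g(ne)=ng(e)$.

\begin{prop}\label{compare}
Let $e$ be $R$-primitive for both $\mu$ and $\mu'$. Let $k\in R^\times$ be an odd positive integer with $kw(e)-w'(e)\in g(e)R$. Then $\Psi^k\F^n_\mu(e)\cong\F^n_{\mu'}(e)$ for all $n$.
\end{prop}

\begin{proof}
By Theorem \ref{thm1}(c), we may assume that both motives are nonzero. Their endomorphism rings are local, by Proposition \ref{localring}, or by Proposition \ref{nil} if $R=\Q$.

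It suffices to find an open set $U$ over which they are isomorphic and nonzero. Indeed, by \eqref{loc}, an isomorphism over $U$ and its inverse extend to $X(ne)$. Their composites differ from the identities by elements of proper ideals, and so they are invertible.

\emph{Case 1: $\chi(e,e)\geq0$.} Proposition \ref{roots} gives $g(e)=1$. Choose an integral form $\ell$ with $\ell(e)=w(e)$. For $A=(e,\dots,e)$, the local model shows that $U=X_A$ is open and smooth, and that $\prod_iz_i^{w(e)}$ is the only allowed monomial. So $\det^\ell$ generates the window over $U$, and $\F^n_\mu(e)_U\cong D^b(U)$. The same holds for $\mu'$, and $\Psi^k$ fixes $D^b(U)$.

\emph{Case 2: $\chi(e,e)<0$, and $n$ is a power of $p$ (or $n=1$ if $R=\Q$).} The vector $ne$ is stable, and $\F^n_\mu(e)=\M_\mu(ne)$ near the generic point $x$ of $X(ne)$. Over $x$ the stack is a $\mathbb G_m$-gerbe. Its Brauer class $\alpha$ has order dividing $g(ne)$, because the tautological bundles have weight one and their ranks are the coordinates of $ne$. Let $\mathcal B_j$ be the category of complexes of weight $j$ on the gerbe. The two windows restrict to $\mathcal B_{w(ne)}$ and $\mathcal B_{w'(ne)}$.

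The fibre $P$ of $Y(ne)$ over $x$ is a Severi--Brauer variety. By \cite[Section 8]{Qu}, the ring $K_0(P\times P)\otimes R$ acts faithfully on $K_0(P_K)\otimes R$. Pullback identifies $\mathcal B_j$ with the summand of $D^b(P)$ cut out by an idempotent $\pi_j$ whose image is $R[\OO(j)]$. By \eqref{adams}, $\Psi^k\pi_j$ has image $R[\OO(kj)]$. Idempotents with the same image in a faithful module define isomorphic summands. Hence $\Psi^k\mathcal B_j\cong\mathcal B_{kj}$.

By \eqref{mult}, the class $\alpha^{kw(ne)-w'(ne)}$ has order invertible in $R$. Its index $r$ has the same prime factors, so $r\in R^\times$. Tensoring with a twisted bundle of rank $r$, and with its dual, gives maps between $\mathcal B_{kw(ne)}$ and $\mathcal B_{w'(ne)}$ whose composites are $r^2$. Thus our two motives are isomorphic over $x$. The isomorphism spreads out to an open neighbourhood.

\emph{Case 3: $\chi(e,e)<0$, and $n$ is arbitrary.} For $R=\Q$, take symmetric powers in Case 2. For $R=\Z_{(p)}$, write $n=\sum_rb_rp^r$ with $0\leq b_r<p$, and put
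\[\mathbb E_\mu=\bigotimes_r\Sym^{b_r}\F_\mu^{p^r}(e).\]
Case 2 gives $\Psi^k\mathbb E_\mu\cong\mathbb E_{\mu'}$.

Let $A$ be the partition containing $b_r$ copies of $p^re$. Every other partition $A'$ in its class has more parts. So the complement $U$ of the closures of these $X_{A'}$ contains $x_A$. Over $U$, the functors $\Phi_x$ vanish on $\mathbb E_\mu$ and on $\F^n_\mu(e)$ except at $x_A$, where both values have rank one. As in the proof of Theorem \ref{thm1}(b), the composite of the maps induced by $\Delta$ and $m$ is $\prod_rb_r!$, which is a unit. By Corollary \ref{crit}, $\mathbb E_\mu\cong\F^n_\mu(e)$ over $U$. The same holds for $\mu'$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
(a) By Propositions \ref{psi} and \ref{compare}, it is enough to find a suitable $k$. If $g(e)\in R^\times$, take $k=1$. Otherwise $e=pf$, where $f\in\Gamma$ lies in neither $\Gamma_\mu$ nor $\Gamma_{\mu'}$. Then $pw(f)$ and $pw'(f)$ are integers prime to $p$. Choose an odd positive $k$, prime to $p$, with $kpw(f)-pw'(f)\in g(e)R$. Formula \eqref{mult}, applied to $pf$, gives $kw(e)-w'(e)\in g(e)R$.

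(b) Modulo $\Z$, the functions $w$ and $w'$ extend to characters of finite order of the lattice generated by $\Gamma$. They have the same kernel, since $\Gamma$ surjects onto every finite quotient of this lattice. So $w'\equiv kw$ modulo $\Z$ for some $k$ prime to their common order. We may choose $k$ positive, odd and invertible in $R$.

Write $e\in\Gamma_\mu$ as $g(e)f$. Formula \eqref{mult} gives $kw(e)-w'(e)\in g(e)\Z$. Hence Proposition \ref{compare} applies, with this one value of $k$, to all the factors in \eqref{pbw}. Therefore $\Psi^k\M_\mu(d)\cong\M_{\mu'}(d)$, and Proposition \ref{psi} completes the proof.
\end{proof}

\end{document}
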